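\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\ze}{\zeta}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\HH}{\widetilde{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
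\numberwithin{equation}{section}

\begin{document}

\title[Finite time blow-up for spin models]{Finite time blow-up for certain spin models in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that exactly one of the four spin-field models studied by Bejenaru, Ionescu and Kenig is globally regular for large data, namely the defocusing Ishimori system. For both elliptic models we construct classical solutions which concentrate an explicit stationary map in finite time. For the elliptic model with hyperbolic target we also show that equivariant data of finite mass and negative energy blow up in both time directions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

For $\mu=\pm1$ let $\eta_\mu=\mathrm{diag}(\mu,1,1)$, $v\cdot_\mu w={}^tv\,\eta_\mu w$, and $v\times_\mu w=\eta_\mu(v\times w)$. Let $S_\mu$ be the component of $\{y\in\R^3:y\cdot_\mu y=\mu\}$ containing $e_0=(1,0,0)$, so that $S_1=\mathbb S^2$ and $S_{-1}=\mathbb H^2$. This paper concerns the four systems
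\begin{equation}\label{spin}
\begin{split}
&\pa_ts=s\times_\mu(s_{11}+\ep s_{22})+s_1\ze_2-\ep s_2\ze_1,\\
&\nabla\ze=\nabla\Delta^{-1}[2\mu\, s\cdot_\mu(s_1\times_\mu s_2)],
\end{split}
\end{equation}
where $\ep,\mu\in\{-1,1\}$, $s:\R^2\times I\to S_\mu$, and subscripts on $s$ and $\ze$ denote derivatives. For $\ep=-1$ these are the integrable Ishimori systems \cite{Is}. For $\ep=1$ they are the incompressible spin fluid and its hyperbolic analogue. The cases $\mu=1$ and $\mu=-1$ are customarily called focusing and defocusing.

Let $\HH^k=\{f\in C^1_b(\R^2:S_\mu):\nabla f\in H^{k-1}\}$ and $|Ds|^2=s_1\cdot_\mu s_1+s_2\cdot_\mu s_2$. The local theory is due to Bejenaru, Ionescu and Kenig \cite[Theorems 1.1, 1.2, and section 3]{BIK}.

\begin{theoremA}
Each $f\in\HH^k$, $k\geq10$, is the value at $t=0$ of a unique maximal solution $s\in C(I(f):\HH^k)$ of \eqref{spin}. The norm $\||Ds|\|_{L^4_{x,t}}$ diverges at any finite endpoint of $I(f)$. Given a compact subinterval of $I(f)$, the solutions with data close to $f$ in $\HH^k$ exist on it, with uniform bounds.
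\end{theoremA}

The value $k=10$ is fixed in \cite{BIK} for definiteness, and the proofs apply to any larger integer. Solutions are global when $\||Df|\|_{L^2}$ is small \cite{ChPa,BIK}; see \cite{ZZ} for the small-data theory of the Ishimori system with an arbitrary coupling constant. For $\ep=\mu=-1$, large data which are constant outside a compact set also give global solutions \cite[Theorem 6.1]{BIK}. The introduction of \cite{BIK} raises the problem of proving the same for the defocusing non-integrable model $(\ep,\mu)=(1,-1)$.

We show that this last statement is false, and we decide the large-data question for all four models.

\begin{theorem}\label{thm1}
One has $I(f)=\R$ for all $f\in\HH^{10}$ if and only if $\ep=\mu=-1$. In that case $\||Ds|\|_{L^4(\R^2\times\R)}\leq C(\||Df|\|_{L^2})$. In each of the other three cases, and for every $k\geq10$, there is $f\in\HH^k$ with $\sup I(f)<\infty$.
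\end{theorem}

The integrable cases are short consequences of earlier work. The case $(-1,-1)$ follows by combining \cite{BIK} with the theorem of Nachman, Regev and Tataru \cite{NRT} on the Davey--Stewartson II equation. In the case $(-1,1)$ we use a degenerating member of Ishimori's family of rational solutions \cite{Is}; it is a spin counterpart of the singular Davey--Stewartson solutions of Taimanov \cite{Ta}. The substance of the paper is the elliptic case $\ep=1$, where we know of no earlier blow-up result for either target.

Let $(\rho,\theta)$ be polar coordinates, and $J(y_0,y_1,y_2)=(0,-y_2,y_1)$. A map is $m$-equivariant if it has the form $e^{m\theta J}u(\rho)$. For $\ep=1$ the relevant energy is
\begin{equation}\label{energy}
E(s)=\int_{\R^2}\Big(|Ds|^2+\frac\mu2|\nabla\ze|^2\Big)\,dx.
\end{equation}
It is indefinite precisely when the target is hyperbolic.

\begin{theorem}\label{thm2}
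Assume $(\ep,\mu)=(1,-1)$ and $m\geq1$. If $f\in\HH^{10}$ is $m$-equivariant, $f-e_0\in L^2$, and $E(f)<0$, then $I(f)$ is bounded. There are such data with $f-e_0\in C_0^\infty$.
\end{theorem}

For the sphere the energy is positive, and a different mechanism is needed. For either target, \eqref{spin} with $\ep=1$ has the stationary solution
\begin{equation}\label{bubble}
\mathcal Q(x)=\Big(1-\frac{4\mu|x|^2}{1+|x|^4},\ \frac{2\sqrt2\,(1-\mu|x|^2)}{1+|x|^4}\,x\Big).
\end{equation}
It is not a harmonic map, and for $\mu=1$ it has degree zero. Our last theorem shows that it can collapse.

\begin{theorem}\label{thm3}
Assume $\ep=1$, $\mu=\pm1$, and $k\geq10$. There are $t_0>0$ and a $1$-equivariant solution $s\in e_0+C((0,t_0):H^k)$ of \eqref{spin} such that $\sup_t\||Ds(t)|\|_{L^2}<\infty$ and
\begin{equation*}
s\Big(\frac{t}{(\log t)^2}\,x,\,t\Big)\longrightarrow\mathcal Q(x)\quad\text{ in }C^1_{\mathrm{loc}}(\R^2)\quad\text{ as }t\downarrow0.
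\end{equation*}
In particular, $|Ds(0,t)|\approx(\log t)^2/t$.
\end{theorem}

The closest results concern Schr\"odinger maps, that is, \eqref{spin} with $\ep=1$ and without $\ze$. Equivariant Schr\"odinger maps into $\mathbb H^2$ are global \cite{BIKT}, so the blow-up for $\mu=-1$ is caused by the transport term. For the target $\mathbb S^2$, collapsing harmonic maps were constructed by Merle, Rapha\"el and Rodnianski \cite{MRR}, with the rate of Theorem \ref{thm3}, and with other rates in \cite{Pe,JXYZ}. Unlike those maps, $\mathcal Q$ is a saddle point of the energy and is exponentially unstable. In this respect it resembles the ground state of the energy-critical NLS, for which see \cite{Sc,Ki}.

The paper is arranged as follows. In section \ref{equi} we put the equivariant system in Hamiltonian form. In section \ref{virial} we prove Theorem \ref{thm2} by a localized virial argument in the tradition of \cite{OT,BHL}; the same momentum density appears in \cite{BIKT}.

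In section \ref{approx} we construct approximate solutions of arbitrary accuracy. The splitting into inner and outer problems, and the treatment of the nonlocal equation for the scale by truncating its kernel, are adapted from the work of D\'avila, del Pino and Wei \cite{DPW} on the harmonic map flow; see also \cite{BHK}.

In section \ref{exact} we prove Theorem \ref{thm3} by solving away from the singular time, as in \cite{Pe}. We use an energy with a virial correction, an idea from \cite{RS,Je}, and we select the unstable mode by a topological argument, as in \cite{CMM}. A weighted $L^2$ norm at the scale $\sqrt t$ controls the two zero resonances.

In section \ref{ishi} we treat the Ishimori systems and finish the proof of Theorem \ref{thm1}. The appendix contains the proof of a spectral lemma.

\section{The equivariant spin system}\label{equi}

We assume $\ep=1$ until section \ref{ishi}. We write $\si=\rho^2$, $\DD=\rho\pa_\rho$, $\int f=\int_0^\infty f\rho\,d\rho$, and $\ip fg=\Re\int f\overline g$.

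\subsection{Hamiltonian form}
Let $s=e^{m\theta J}u(t,\rho)$, with $u=(u_0,u_1,u_2)$ and $u(t,0)=e_0$. Since $u_1^2+u_2^2=\mu(1-u_0^2)$, we have $\det(u,\pa_\rho u,Ju)=-\mu\pa_\rho u_0$. Thus $\Delta\ze=-2m\rho^{-1}\pa_\rho u_0$, and
\begin{equation*}
\pa_\rho\ze=\frac{2m(1-u_0)}\rho,\qquad s_1\ze_2-s_2\ze_1=-\frac{2m^2(1-u_0)}{\si}Js.
\end{equation*}
Using $Ju=-u\times_\mu e_0$ and $J^2u=u_0e_0-u$, we see that \eqref{spin} is equivalent to
\begin{equation}\label{profile}
\pa_tu=u\times_\mu\big(\pa_\rho^2u+\rho^{-1}\pa_\rho u+m^2\si^{-1}(2-u_0)e_0\big).
\end{equation}
This equation is invariant under $(t,u_2)\to(-t,-u_2)$. The tangential part of the expression in parentheses is minus the gradient of
\begin{equation*}
\EE=\frac12\int\Big(\pa_\rho u\cdot_\mu\pa_\rho u+\frac{\mu m^2(1-u_0)(3-u_0)}{\si}\Big)=\frac{E(s)}{4\pi},
\end{equation*}
and $u\times_\mu$ is the rotation by $\pi/2$ of $T_uS_\mu$. Therefore, in any chart $w\in\C$ of $S_\mu$ which preserves area and orientation, \eqref{profile} reads
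\begin{equation}\label{ham}
\cN(w):=\pa_tw+i\EE'(w)=0,
\end{equation}
where $\EE'$ is the gradient with respect to $\ip\cdot\cdot$. Since $\pa_ts\in C(I:L^2)$, the condition $s-e_0\in L^2$ is propagated. Such solutions conserve $\EE$. They also conserve the mass $\mathbf M=\int\mu(1-u_0)$, which is the Hamiltonian of the rotations $e^{-\gamma J}$.

\subsection{The stationary solution}
Let $m=1$. Near the geodesic $\{u_2=0\}$ we use the area-preserving coordinate $w=r+ip$, $r\in\R$, $|p|<1/2$, given by
\begin{equation*}
u=\big(\sqrt{1-\mu p^2}\,\cos_\mu r,\ \sqrt{1-\mu p^2}\,\sin_\mu r,\ p\big).
\end{equation*}
Here $\cos_\mu,\sin_\mu$ are circular for $\mu=1$ and hyperbolic for $\mu=-1$. Both $0$ and $w_\infty=(1+\mu)\pi$ represent $e_0$. We write $\widetilde w=w/\rho$, and call $w$ smooth if $\widetilde w$ is a smooth function of $\si\geq0$. This is equivalent to the smoothness of $s$.

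Let $H=-\pa_\rho^2-\rho^{-1}\pa_\rho+\rho^{-2}$. Then
\begin{equation}\label{structure}
\EE'(w)=\si^{-1}G(w,\DD w,\DD^2w)=\bg(w)Hw+\Gamma(w)(w_\rho,w_\rho)+\si^{-1}K(w).
\end{equation}
Here $\bg=\mathrm{diag}(1-\mu p^2,(1-\mu p^2)^{-1})$ is the metric, $\Gamma$ and $K$ are smooth and odd, and $K=O(|w|^3)$. The function $G$ is smooth and odd about each of the points $(0,0,0)$ and $(w_\infty,0,0)$. The linearization of $\EE'$ at both points is $H$.

Let $q=4\si/(1+\si^2)$. The map \eqref{bubble} corresponds to a real function $Q$ with $Q(0)=0$, $Q(\infty)=w_\infty$, $\cos_\mu Q=1-\mu q$, and
\begin{equation*}
\DD Q=2\sqrt2Z_1,\quad\sin_\mu Q=2\sqrt2Z_2,\qquad Z_1=\frac{\rho(1+\mu\si)}{1+\si^2},\quad Z_2=\frac{\rho(1-\mu\si)}{1+\si^2}.
\end{equation*}
We have $(\DD Q)^2=q(2+\mu q)=\mu(1-u_0)(3-u_0)$. Differentiating this first integral, and using that $\EE$ is even in $p$, we get $\EE'(Q)=0$.

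For $z=\la e^{i\gamma}$ with $|\gamma|$ small, let $Q_z$ be the coordinate of the stationary profile obtained by dilating by $\la$ and applying $e^{\gamma J}$. Let $\cL_z=\EE''(Q_z)$; this operator is only real-linear. Near infinity $Q_z-w_\infty$ is an odd smooth function of $\la/\rho$, and
\begin{equation}\label{tail}
Q_z-w_\infty=-c_0z/\rho+O(\la^3/\rho^3),\qquad c_0=2\sqrt2\mu.
\end{equation}
The parity of $G$ then gives
\begin{equation}\label{LminusH}
\cL_z-H=\la^{-2}\sum_{j=0}^2b_j(\si/\la^2,\gamma)\DD^j,\qquad|\pa_\si^n\pa_\gamma^lb_j(\si,\gamma)|\lesssim(1+\si)^{-2-n}.
\end{equation}
Expanding $\EE$ at $Q$, we find $\cL_1(h_1+ih_2)=L_1h_1+iL_2h_2$, where
\begin{equation}\label{L12}
L_1=H+\frac{2\mu q-2q^2}\si,\qquad L_2=H-\frac{2\mu q+2q^2}{\si},\qquad L_jZ_j=0.
\end{equation}

For profiles, $H^k$ denotes the space with norm $\|(1+H)^{k/2}h\|_{L^2}$. Equivalent norms are $\|he^{i\theta}\|_{H^k(\R^2)}$ and $\|\widetilde h\|_{H^k(\R^4)}$. Let $\|h\|_X^2=\int(|h_\rho|^2+|h|^2/\si)$. The functions $Z_j$ belong to $X$ but not to $L^2$.

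\begin{lemma}\label{spectral}
There are $\kappa>0$ and smooth, rapidly decreasing $Y_\pm$ such that $\cL_1Y_\pm=\pm i\kappa Y_\pm$ and $\ip{iY_+}{Y_-}=1$. If $h^\perp$ is the component of $h\in X$ which is $X$-orthogonal to $Z_1$ and $iZ_2$, then
\begin{equation*}
c\|h^\perp\|_X^2\leq\ip{\cL_1h}h+C\ip{ih}{Y_+}^2+C\ip{ih}{Y_-}^2
\end{equation*}
for some constants $c,C>0$.
\end{lemma}

We prove this lemma in the appendix.

\section{Proof of Theorem \ref{thm2}}\label{virial}

By uniqueness the solution remains $m$-equivariant. Let $n=u_0-1\geq0$. We use the global area-preserving chart
\begin{equation*}
w=\sqrt{2/(n+2)}\,(u_1+iu_2)=\sqrt{2n}\,e^{i\phi}
\end{equation*}
of $\mathbb H^2$. In this chart $2\EE=\int(K_1+K_2+U)$, where
\begin{equation*}
K_1=\frac{n_\rho^2}{n(n+2)},\qquad K_2=n(n+2)\phi_\rho^2,\qquad U=\frac{m^2n(2-n)}{\si}.
\end{equation*}
The set $\{w=0\}$ can be ignored, since $w_\rho=0$ almost everywhere on it.

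Let $a(\rho)=Ra_0(\rho/R)$, where $a_0$ is smooth, concave, equal to $\rho$ on $[0,1]$, and constant on $[2,\infty)$. Then $a'\leq a/\rho$, and $b=a'+a/\rho$ satisfies $0\leq b\leq2$ and $|b'|\lesssim1/R$. The operator $\Lambda_a=a\pa_\rho+b/2$ is skew-symmetric. Define
\begin{equation*}
P=\ip{iw}{\Lambda_aw}=2\int an\phi_\rho.
\end{equation*}
By \eqref{ham}, $P'=2\ip{\EE'(w)}{\Lambda_aw}$. This is the variation of $2\EE$ under $\delta n=an_\rho+bn$, $\delta\phi=a\phi_\rho$. Integrating by parts in the terms coming from $a\pa_\rho$, we obtain
\begin{equation*}
\begin{split}
P'=\int\Big\{&\Big(a'-\frac a\rho\Big)(K_1+K_2-U)+\frac{2b'n_\rho}{n+2}\\
&+b\Big[\frac{2K_1}{n+2}+\frac{2n+2}{n+2}K_2+\frac{2m^2(n-n^2)}{\si}\Big]\Big\}.
\end{split}
\end{equation*}
The coefficient of $K_1$ is at most $2$, and that of $K_2$ is at most $4-4/(n+2)$. For $\rho\leq R$ the potential terms add up to $4m^2(n-n^2)/\si\leq4U$. Moreover $|n_\rho|/\sqrt{n+2}=(nK_1)^{1/2}$. Hence, with $\mathbf K=\int K_1$ and $\mathbf M=\int n$,
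\begin{equation}\label{vir}
P'\leq8\EE-2\mathbf K-4\int n\phi_\rho^2+C\int_{\rho\geq R}\frac{n+n^2}\si+\frac CR(\mathbf M\mathbf K)^{1/2}.
\end{equation}
Integrating $|\pa_\rho\sqrt{n+2}|=(nK_1)^{1/2}/2$ from infinity gives $n\lesssim1+\mathbf M\mathbf K/R^2$ for $\rho\geq R$. The last integral in \eqref{vir} is therefore $O(\mathbf MR^{-2}+\mathbf M^2\mathbf KR^{-4})$.

Since $\EE<0$ and $\mathbf M>0$ are conserved, we can fix $R$ so large that, on all of $I(f)$,
\begin{equation*}
P'\leq4\EE-4\int n\phi_\rho^2\leq-4|\EE|-\frac{P^2}{\|a\|_{L^\infty}^2\mathbf M}.
\end{equation*}
Thus $(\arctan P)'\leq-c<0$ on $I(f)$, so $I(f)$ is bounded.

To produce data of negative energy, take $u=(\cosh r,\sinh r,0)$. Let $\cosh r=4$ for $0\leq\log\rho\leq T$, and let $r$ decrease smoothly to $0$ in the two adjacent unit intervals of $\log\rho$, in a way independent of $T$. Then $2\EE=-3m^2T+O(1)$, which is negative for large $T$. \qed

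\section{The approximate solution}\label{approx}

In this section and the next, $m=1$ and $w=r+ip$. For small $t>0$ let
\begin{equation*}
L=\log(1/t),\qquad\ell=t/L^2,\qquad\tau=t+\si,\qquad[v]=\sum_{j=0}^2\big(|\DD^jv|+t|\pa_t\DD^jv|\big).
\end{equation*}

\begin{proposition}\label{appsol}
There are an absolute constant $C$ and, for each integer $k$, a number $M=M(k)$ with the following property. Given $N\geq1$ and $\delta>0$, there are $t_0>0$, a function $\xi=\la e^{i\gamma}$ on $(0,t_0]$, and a smooth profile $W(t,\rho)$, equal to $w_\infty$ for $\rho\geq1$, such that:

(a) $\xi/\ell\to1$ as $t\to0$, $|\xi/\ell-1|\leq\delta$, and
\begin{equation}\label{param}
t|\la'|+t^2|\la''|\leq C\la,\qquad t|\gamma'|+t^2|\gamma''|\leq C/L.
\end{equation}

(b) The difference $v=W-Q_\xi$ satisfies
\begin{equation}\label{vbound}
\begin{split}
&[v]\leq\min(\delta,\rho\tau^{-1/10})\quad\text{ for all }\rho,\\
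&[v]\leq C(\la/t)\rho\log(2+\rho/\la)\quad\text{ for }\rho\leq t^{3/4}.
\end{split}
\end{equation}

(c) The derivatives in $(t,\si)$ of order at most $10k$ of $\gamma$ and $W/\rho$ are bounded by $t^{-M}$. Those of $\cN(W)/\rho$ are bounded by $t^{3N}$.
\end{proposition}

The proof uses three classes of symbols. An exponent $a-$ means that the estimate holds for every exponent smaller than $a$. Let $\cT^a$ be the class of smooth functions of small $t>0$ with $|c^{(j)}(t)|\lesssim t^{a-j-}$ for all $j$. Let $\cS^a$ be the class of functions $v=\rho\widetilde v$, with $\widetilde v$ smooth in a punctured neighborhood of the origin in the closed quadrant $\{t\geq0,\si\geq0\}$, such that
\begin{equation*}
|\pa_t^l\pa_\si^j\widetilde v|\lesssim\tau^{a-l-}(\si+t^2)^{-j}\qquad\text{ for all }j,l\geq0.
\end{equation*}
Finally let $\cF^a=(\si+t^2)^{-1}\cS^a$. Corrections will lie in $\cS^a$ and errors in $\cF^a$. Notice that $\DD$ preserves $\cS^a$, that $\pa_t$ and $H$ map $\cS^a$ to $\cF^a$, and that $\cS^a\subseteq\cF^{a+1}$.

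Fix a smooth $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2]$, and let $\chi=\chi_0(\si/t)$. On the support of $\chi$ we have $\tau\approx t$, so the classes absorb powers of $L$ there. We also fix an irrational number $\om\in(0,1/6)$.

\subsection{The outer and the inner problems}
Since $H(\rho\widetilde g)=-\rho(4\si\pa_\si^2+8\pa_\si)\widetilde g$, a smooth profile $g$ solves $Hg=f$ if and only if
\begin{equation}\label{volterra}
\pa_\si\widetilde g(\si)=-\frac14\int_0^1y\widetilde f(y\si)\,dy.
\end{equation}
In particular, for each integer $n\geq0$ the equation $(\pa_t+iH)g=0$ has a solution $\Pi_n\in\cS^n$ for which $\widetilde\Pi_n$ is a homogeneous polynomial in $(t,\si)$ and $\widetilde\Pi_n(t,0)=t^n$.

\begin{lemma}\label{outer}
If $a\geq0$ and $e\in\cF^a$, then there is $g\in\cS^a$ with $(\pa_t+iH)g=e$ near the origin. More precisely, if $e$ is cut off to have compact support, then $g$ can be taken to be
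\begin{equation}\label{duhamel}
-\int_t^\infty e^{-i(t-t')H}e(t')\,dt'
\end{equation}
minus a linear combination of the $\Pi_n$.
\end{lemma}

\begin{proof}
Decompose $e$ smoothly into pieces supported where $\tau\approx\nu^2$, with $\nu\lesssim1$ dyadic. Write each piece as $\nu^{2a-1}e_\nu(t/\nu^2,\rho/\nu)$, and its contribution to \eqref{duhamel} as $\nu^{2a+1}g_\nu(t/\nu^2,\rho/\nu)$. Then $e_\nu$ is supported where $\tau\approx1$, $g_\nu$ vanishes for $t\geq C$, and
\begin{equation*}
|\pa_t^l\pa_\si^j\widetilde e_\nu|\lesssim\nu^{0-}(\si+\nu^2)^{-1-j},\qquad Hg_\nu=i\pa_tg_\nu-ie_\nu.
\end{equation*}
Since \eqref{duhamel} commutes with $\pa_t$, we have $\|\pa_t^lg_\nu\|_{L^2}\lesssim\nu^{0-}$ for all $l$ and $t\geq0$.

The same bound holds with any weight $(1+\rho)^n$, by induction on $n$. Indeed, the weighted $L^2$ identity requires only a bound on $(1+\rho)^{n-1}\pa_\rho\pa_t^lg_\nu$ in $L^2$, and this follows from the formula for $Hg_\nu$ and the induction hypothesis. By elliptic regularity, all Schwartz seminorms of $\pa_t^lg_\nu$ in $\{\si\geq1\}$ are $O(\nu^{0-})$.

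For $\si\leq1$, \eqref{volterra} and the Cauchy--Schwarz inequality give $|\pa_\si\pa_t^l\widetilde g_\nu|\lesssim\nu^{0-}/\si$, hence $|\pa_t^l\widetilde g_\nu|\lesssim\nu^{0-}\log(2/\si)$. Inserting this in \eqref{volterra} gives $|\pa_t^l\widetilde g_\nu|\lesssim\nu^{0-}$. Differentiating \eqref{volterra}, and using $y\si+\nu^2\geq y(\si+\nu^2)$, we get inductively
\begin{equation}\label{piece}
|\pa_t^l\pa_\si^j\widetilde g_\nu|\lesssim\nu^{0-}(\si+\nu^2)^{-j}.
\end{equation}
In the region $\tau\ll1$ the source vanishes, and the same argument gives \eqref{piece} without the last factor.

Now subtract from each $\widetilde g_\nu$ the terms of degree less than $a$ of its Taylor series at $t=\si=0$. Each homogeneous term is a multiple of some $\widetilde\Pi_n$. In the original variables its coefficient is $O(\nu^{2a-2n-})$, which is summable in $\nu$. To sum the remainders at a given point, we use Taylor's formula for $\nu^2\gg\tau$, the bound \eqref{piece} for $\nu^2\approx\tau$, and the Schwartz bounds for $\nu^2\ll\tau$. In the last two ranges the subtracted terms contribute $O(\nu^{2a-2n-}\tau^n)$, $n<a$. The resulting geometric series, and those for the derivatives, give the bounds defining $\cS^a$.
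\end{proof}

\begin{lemma}\label{inner}
Let $0<\beta<1$, and let $z$ be close to $1$. If $|\pa_\si^j\widetilde f|\lesssim(1+\si)^{\beta-2-j}$ for all $j$, then there are $c\in\C$ and $V$ such that
\begin{equation*}
\cL_z(c\rho+V)=f,\qquad|\pa_\si^j\widetilde V|\lesssim(1+\si)^{\beta-1-j}\quad\text{ for all }j.
\end{equation*}
The map $f\to(c,V)$ is real-linear, continuous, independent of $\beta$, and smooth in $z$.
\end{lemma}

\begin{proof}
After multiplication by $\bg(Q_z)^{-1}$, the equation $\cL_zg=f$ becomes
\begin{equation*}
Hg=\bg(Q_z)^{-1}f+a_0g+a_1\DD g,
\end{equation*}
where $a_0,a_1$ obey the bounds in \eqref{LminusH}. By \eqref{volterra} this is a Volterra equation, with a unique smooth solution satisfying $\widetilde g(0)=0$. The coefficients are integrable in $\si$, so Gronwall's inequality bounds $|\widetilde g|+\si|\pa_\si\widetilde g|$. Then \eqref{volterra} and its derivatives give $|\pa_\si^j\widetilde g|\lesssim(1+\si)^{\beta-1-j}$ for $j\geq1$. We take $c=\widetilde g(\infty)$ and $V=g-c\rho$. The derivatives in $z$ solve equations of the same type.
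\end{proof}

Next we describe the wave generated by the tail \eqref{tail}. For $\Re z>0$ let $\varphi_z=(1-e^{-\si/(4z)})/\rho$, so that $\pa_z\varphi_z=-H\varphi_z$. For $\xi\in\cT^{1+a}$ and $f\in\cT^a$, $a\geq0$, define
\begin{equation*}
\begin{split}
&S[\xi]=\chi\xi'\varphi_{\ell^2}+\xi\,[\pa_t+iH,\chi]\rho^{-1}\in\cF^a,\\
&I[f](t)=\int_t^{t_1}\frac{f(t')\,dt'}{t'-t+i\ell(t')^2}.
\end{split}
\end{equation*}
Here $t_1>0$ is small. Changing it modifies $I[f]$ by a function which is smooth up to $t=0$. Let $\Theta$ be the solution of $iH\Theta=c_0\varphi_{\ell^2}$ with $\widetilde\Theta(0)=0$. By \eqref{volterra}, $\widetilde\Theta$ is a fixed function of $\si/\ell^2$, of logarithmic growth, whose derivative is a symbol of order $-1$.

\begin{lemma}\label{field}
If $\xi\in\cT^{1+a}$, $a\geq0$, then there is $\Phi\in\cS^a$ with $(\pa_t+iH)\Phi=c_0S[\xi]$. Its trace $c_\Phi=\widetilde\Phi(\cdot,0)$ belongs to $\cT^a$, and $c_\Phi+(ic_0/4)I[\xi']$ is smooth up to $t=0$. Moreover
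\begin{equation}\label{Philocal}
\Phi-c_\Phi\rho-\xi'\Theta\in(\si/t)\cS^a\qquad\text{ in the region }\si\leq2t.
\end{equation}
These properties persist if we add multiples of $\Pi_n$, $n\geq a$, to $\Phi$.
\end{lemma}

\begin{proof}
Cut $\xi$ off so that it vanishes for $t\geq t_1$, and apply Lemma \ref{outer}. The function
\begin{equation*}
(\chi-1)\frac\xi\rho-\int_t^{t_1}\xi'(t')\varphi_{\ell(t')^2+i(t-t')}\,dt'
\end{equation*}
lies in $L^2$ for $t>0$, vanishes for $t\geq t_1$, and has trace $-(i/4)I[\xi']$. Applying $\pa_t+iH$ to it gives $S[\xi]+(1-\chi)\xi'(\varphi_{\ell^2}-1/\rho)$. The last term is a Schwartz function vanishing to infinite order at $t=0$, so its contribution to \eqref{duhamel} is smooth up to $t=0$. This identifies the trace.

For $\si\leq t$ we have $H(\Phi-\xi'\Theta)=i\pa_t\Phi$, and \eqref{Philocal} follows from \eqref{volterra}. For $\si\approx t$ it is immediate.
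\end{proof}

\subsection{The equation for the scale}

\begin{lemma}\label{scale}
Let $B$ be a smooth function near $1\in\C$, with values in the real-linear maps of $\C$, and let $\cI[\xi]=I[\xi']+B(\xi/\ell)\xi'$.

(a) There is $\xi_0\in\cT^1$ such that $\cI[\xi_0]\in\C+\cT^\om$ and
\begin{equation}\label{xi0}
\xi_0'=L^{-2}+O(L^{-5/2}),\qquad t\xi_0''=O(L^{-3}).
\end{equation}

(b) Assume $\xi-\xi_0\in\cT^{1+\om}$, $a\geq\om$ is not an integer, and $c\in\cT^a$. Then there is $\xi_1\in\cT^{1+a}$ such that $\cI[\xi+\xi_1]-\cI[\xi]-c$ is the sum of a polynomial and an element of $\cT^{a+\om}$.
\end{lemma}

\begin{proof}
Let $f\in\cT^a$ and let $n$ be the least integer greater than $a$. If $a=0$, assume also that $f=O(L^{-2})$. We claim that, modulo polynomials and $\cT^{a+\om}$,
\begin{equation}\label{trunc}
I[f]\equiv\big[(1-\om)L+4\log L-i\pi/2\big]f+Af+F_nf,
\end{equation}
where
\begin{equation*}
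\begin{split}
&Af=\int_{t^\om}^1f(t+ty)\,\frac{dy}y,\\
&F_nf=\int_{2t}^{t_1}\Big(\frac t{t'}\Big)^n\frac{f(t')\,dt'}{t'-t}-\sum_{j=0}^{n-1}t^j\int_0^{2t}\frac{f(t')\,dt'}{t'^{\,j+1}}.
\end{split}
\end{equation*}
To see this, write $t'=t+ty$. For $y\leq t^\om$ we replace $f(t')$ and $\ell(t')$ by their values at $t$, with an error $O(t^{a+\om-})$. The remaining integral, $\int_0^{t^\om}(y+i\ell^2/t)^{-1}dy$, equals the bracket in \eqref{trunc} up to $O(t^{1-\om})$. For $t^\om\leq y\leq1$ we drop $i\ell^2$, with an error $O(t^{a+1-\om-})$. These bounds are stable under $t\pa_t$.

For $y\geq1$ we drop $i\ell^2$ as well. The $j$th derivative of the error is $O(t^{a+1-j-})$ for $j>a+1$, so the error is a polynomial plus an element of $\cT^{a+1}$. Finally we use
\begin{equation*}
\frac1{t'-t}=\sum_{j<n}\frac{t^j}{t'^{\,j+1}}+\Big(\frac t{t'}\Big)^n\frac1{t'-t}.
\end{equation*}
This proves \eqref{trunc}.

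Below, the right-hand side of each fixed point equation is multiplied by $\chi_0(t/t_2)$, and $o(1)$ refers to $t_2\to0$. For a weight $\varpi$ equal to a power of $t$ or of $L$, the bound $|f|\leq\varpi$ implies $|Af|\leq(\om L+O(1))\varpi$. Also
\begin{equation}\label{commA}
t\pa_tAf=A(tf')-\om f(t+t^{1+\om}),
\end{equation}
and $t\pa_t$ commutes with $F_n$ up to a smooth boundary term of size $O(t^n)$.

(a) Let $f=\xi_0'$ and $\xi_0=\int_0^tf\,dt'$. By \eqref{trunc} with $n=1$, it suffices to solve
\begin{equation}\label{fix}
f=\frac1L\int_0^tf(t')\frac{dt'}{t'}+\Big(\om-\frac AL\Big)f-\frac{\mathcal R(f)}L,
\end{equation}
where
\begin{equation*}
\mathcal R(f)=\Big[4\log L-\frac{i\pi}2+B\Big(\frac{\xi_0}\ell\Big)\Big]f+\int_{2t}^{t_1}\frac{tf(t')\,dt'}{t'(t'-t)}-\int_t^{2t}f(t')\frac{dt'}{t'}.
\end{equation*}
The function $L^{-2}$ solves \eqref{fix} up to $O(L^{-3}\log L)$. We regard \eqref{fix} as an equation for $f-L^{-2}$ in the unit ball of the norm $\sup L^{5/2}|\cdot|$. The three terms on the right have Lipschitz constants $2/3$, $2\om+o(1)$, and $o(1)$. Since $\om<1/6$, the ball is mapped to itself by a contraction if $t_2$ is small.

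Let $m_j=\sup L^3|(t\pa_t)^jf|$, $j\geq1$. Differentiating \eqref{fix} and using \eqref{commA}, we see that one iteration replaces $m_j$ by at most $(2\om+o(1))m_j+C(m_1,\ldots,m_{j-1})$, with $o(1)$ independent of $j$. Thus each $m_j$ stays bounded along the iteration starting from $L^{-2}$. This gives $f\in\cT^0$ and \eqref{xi0}.

(b) Let $f=\xi_1'$. The terms quadratic in $\xi_1$ belong to $\cT^{2a}\subseteq\cT^{a+\om}$. So it suffices to solve
\begin{equation*}
\big[(1-\om)L+4\log L\big]f=c-Af-F_nf-B_1f-B_2\,\frac1t\int_0^tf\,dt',
\end{equation*}
where $B_1,B_2\in\cT^0$ are matrices, which are bounded by \eqref{xi0}. Fix $a_1\in(n-1,a)$. For $a'\in[a_1,a)$, the last three operators are uniformly bounded in the norm $\sup t^{-a'}|f|$. After division by the bracket we obtain a contraction in all these norms, with constant $\om/(1-\om)+o(1)$. Derivatives are estimated inductively as in (a), and we conclude that $f\in\cT^a$.
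\end{proof}

\subsection{Proof of Proposition \ref{appsol}}

\emph{Step 1: expansion of the error.} Assume $\xi\in\cT^1$, $\xi/\ell\to1$, and $g\in\cS^0$. Let $\cP_\xi=\pa_t+iH+i\chi(\cL_\xi-H)$. For $W=w_\infty+\chi(Q_\xi-w_\infty)+g$ we have
\begin{equation}\label{expand}
\cN(W)=\chi\pa_tQ_\xi-c_0\xi\,[\pa_t+iH,\chi]\rho^{-1}+\cP_\xi g+R,\qquad R\in\cF^1.
\end{equation}
Indeed, for $\si\leq t$ the term $R$ is the quadratic Taylor remainder of $i\si^{-1}G$ at $Q_\xi$. Since $G''$ is odd, its values along the segment from $Q_\xi$ to $W$ lie in $t\cF^0+\cS^0\subseteq\cF^1$. They are multiplied by two factors from $\rho^{-1}\cS^0$. For $\si\geq t$, the term $R$ consists of $\si^{-1}$ times expressions of order at least three in elements of $\cS^0$, and of the commutator applied to the remainder in \eqref{tail}. These also belong to $\cF^1$.

Suppose that $\xi$ changes by an element of $\cT^{1+a}$ and $g$ by an element of $\cS^a$, $a>0$. Differentiating the same expressions along the segment shows that $R$ changes by an element of $\cF^{1+a}$. We use the letter $R$ for any term of $\cF^1$ with this property.

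\emph{Step 2: the inner correction.} Let $\Phi$ be given by Lemma \ref{field} with $a=0$, and let
\begin{equation*}
f_\xi=i(\pa_tQ_\xi+c_0\xi'\varphi_{\ell^2})-(\cL_\xi-H)(\xi'\Theta).
\end{equation*}
This has the form $\ell^{-1}f(\rho/\ell,\xi/\ell)\xi'$. By \eqref{tail} and \eqref{LminusH}, the matrix $f$ satisfies the hypothesis of Lemma \ref{inner} for every $\beta>0$. After rescaling we obtain
\begin{equation*}
\cL_\xi\Big(\frac{ic_0}4B(\xi/\ell)\xi'\,\rho+V_\xi\Big)=f_\xi,\qquad V_\xi=\ell\,V(\rho/\ell,\xi/\ell)\xi',
\end{equation*}
for certain fixed smooth matrices $B$ and $V$. We use this $B$ in Lemma \ref{scale}.

Observe that if $V_1\in t^2\cF^a$ in the region $\si\leq2t$, then
\begin{equation}\label{cutV}
\chi V_1\in\cS^a,\qquad\cP_\xi(\chi V_1)-i\chi\cL_\xi V_1\in\cF^{a+1}.
\end{equation}
Also, by \eqref{LminusH}, $\chi(\cL_\xi-H)$ maps $(\si/t)\cS^a$ into $\cF^{a+1}$. Now let
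\begin{equation}\label{ansatz}
W=w_\infty+\chi(Q_\xi-w_\infty)+\Phi+\chi V_\xi+g.
\end{equation}
Combining \eqref{expand}, \eqref{Philocal}, \eqref{cutV}, and $H\rho=0$, we get
\begin{equation}\label{error}
\cN(W)=i\chi\cL_\xi(\mathfrak m\rho)+\cP_\xi g+R,\qquad\mathfrak m=c_\Phi-\frac{ic_0}4B(\xi/\ell)\xi'.
\end{equation}
Here it is understood that, when $\xi$ changes by $\xi_1$, $\Phi$ changes by a function given by Lemma \ref{field} for $\xi_1$. The function $\mathfrak m+(ic_0/4)\cI[\xi]$ is smooth up to $t=0$.

\emph{Step 3: iteration.} We show that for each $a=j\om$, $j\geq1$, one can arrange
\begin{equation}\label{induct}
\xi-\xi_0\in\cT^{1+\om},\qquad\mathfrak m\in\cT^\om,\qquad g\in\cS^\om,\qquad\cN(W)\in\cF^a.
\end{equation}
For $j=1$ we take $\xi=\xi_0$ and $g=0$. We add a multiple of $\Pi_0=\rho$ to $\Phi$ so that $\mathfrak m\in\cT^\om$.

Assume \eqref{induct}, and let $e=\cN(W)$. Lemma \ref{outer} gives $g_1\in\cS^a$ with $(\pa_t+iH)g_1=-e$. By \eqref{LminusH}, Lemma \ref{inner} applies after rescaling to $-\chi(\cL_\xi-H)g_1$ and to its time derivatives. It gives $c\in\cT^a$ and $V_1$ as in \eqref{cutV}, with
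\begin{equation*}
\cL_\xi(c\rho+V_1)=-\chi(\cL_\xi-H)g_1.
\end{equation*}
Since $\chi(1-\chi)(\cL_\xi-H)g_1\in\cF^{a+1}$, it follows that
\begin{equation}\label{solve}
\cP_\xi(g_1+\chi V_1)+e+i\chi\cL_\xi(c\rho)\in\cF^{a+1}.
\end{equation}

By Lemmas \ref{scale}(b) and \ref{field}, we can change $\xi$ by an element of $\cT^{1+a}$, and $\Phi$ by an element of $\cS^a$, so that $\mathfrak m$ increases by $c$ modulo $\cT^{a+\om}$ and a polynomial. This polynomial belongs to $\cT^a$, so it can be removed using the $\Pi_n$ with $n\geq a$. We also add $g_1+\chi V_1$ to $g$.

The change in $\cL_\xi$ acts in \eqref{error} only on $\mathfrak m\rho+g\in\cS^\om$, so it contributes an element of $\cF^{a+\om}$. By \eqref{solve}, the new error belongs to $\cF^{a+\om}$. This completes the induction.

\emph{Step 4: the region $\si\geq t$.} Take $a$ large. Multiply the last three terms of \eqref{ansatz} by $\chi_0(\si/\si_1)$, with $\si_1$ small, and restrict to $t\leq t_0\ll\si_1$. Then $W$ is defined for all $\rho$. The error $e=\cN(W)$ is supported in $\{\si\leq2\si_1\}$ and satisfies the $\cF^a$ bounds there.

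Suppose that $\pa_t^le(0,\rho)=0$ for $l<n$ and $\rho>0$; this is vacuous for $n=0$. Add to $W$ the function
\begin{equation*}
h=-(1-\chi)\int_0^te(t',\rho)\,dt'\in\cS^a.
\end{equation*}
The new error is still in $\cF^a$. For $\si\geq2t$ it equals $i\EE'(W+h)-i\EE'(W)$, so it vanishes at $t=0$ to one more order. After $n$ such steps, Taylor's formula in $t$ gives (c), provided that $n$ is large in terms of $N,k$, and $a$ is large in terms of $n$.

It remains to check (a) and (b). By \eqref{xi0} and \eqref{induct},
\begin{equation*}
t\xi'-\xi=\int_0^tt'\xi''(t')\,dt'=O(tL^{-3}).
\end{equation*}
Hence $t\xi'/\xi=1+O(1/L)$ and $t^2(\xi'/\xi)'=-1+O(1/L)$, which gives (a). The first bound in \eqref{vbound} follows from the $\cS^0$ bounds and \eqref{tail}, if $\si_1$ and then $t_0$ are small. For $\rho\leq t^{3/4}$, \eqref{Philocal} and \eqref{induct} give
\begin{equation*}
v=\frac{ic_0}4B(\xi/\ell)\xi'\rho+\xi'\Theta+V_\xi+v_1,\qquad[v_1]\lesssim\rho\,t^{\om-}.
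\end{equation*}
This proves the second bound. Every constant depending on $N$ or $\delta$ is accompanied by a spare positive power of $t$. Thus, after decreasing $t_0$, the constants $C$ and $M$ are as stated. \qed

\section{Proof of Theorem \ref{thm3}}\label{exact}

We fix an odd integer $k=2n+1\geq13$. The number $\delta$ will be a small absolute constant, $N$ will be large in terms of $k$, and $t_0$ will be small in terms of all of these. The letter $M$ denotes exponents which depend only on $k$. Implicit constants do not depend on $N$.

We rotate the target by $e^{-\gamma(t)J}$. Equation \eqref{ham} becomes
\begin{equation}\label{rot}
\pa_tw+i\big(\EE'(w)+\gamma'\mathbf M'(w)\big)=0.
\end{equation}
We keep the notation $W$ for the rotated approximate solution. Then $v=W-Q_\la$ satisfies \eqref{vbound} up to absolute constants. Proposition \ref{appsol}(c) holds for \eqref{rot}, with $t^{2N}$ in place of $t^{3N}$. Let $\cH(w)=\EE''(w)+\gamma'\mathbf M''(w)$.

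\subsection{Linear and nonlinear estimates}
Let $Z_j^\la=\la^{-1}Z_j(\rho/\la)$. We decompose $h\in H^1$ orthogonally in $X$, as
\begin{equation*}
h=d_1Z_1^\la+id_2Z_2^\la+h^\perp,\qquad d=(d_1,d_2)\in\R^2,
\end{equation*}
and we define
\begin{equation*}
\Omega=\int\frac{\si}{t\tau}|h|^2,\qquad\|h\|_*^2=\|h^\perp\|_X^2+\frac{|d|^2}t+\Omega,\qquad a_\pm=\la^{-2}\ip{ih}{Y_\mp(\cdot/\la)}.
\end{equation*}
Splitting at $\si=t$ for the first bound, we find
\begin{equation}\label{compare}
\|h\|_{L^2}^2\lesssim t\Omega+t\|h^\perp\|_X^2+L|d|^2,\qquad\|h\|_X\lesssim(\sqrt t/\la)\|h\|_*.
\end{equation}

\begin{lemma}\label{low}
There is a quadratic form $\cE=\cE(t,h)$ such that
\begin{equation}\label{coer}
c\|h\|_*^2-C(a_+^2+a_-^2)\leq\cE\leq C\|h\|_*^2,
\end{equation}
and such that regular solutions of $\pa_th=-i\cH(W)h+F$ satisfy
\begin{gather}
|\cE'|\leq Ct^{-1}\|h\|_*^2+Ct^{-2}\|h\|_*\|F\|_{H^1},\label{dE}\\
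|\la^2a_\pm'\mp\kappa a_\pm|\leq C\sqrt t\,\|h\|_*+C\|F\|_{H^1}.\label{da}
\end{gather}
The constants $c,C>0$ are absolute.
\end{lemma}

\begin{proof}
We start with three inequalities. On the annulus $\rho\approx\nu\sqrt t$, where $\nu\in(0,1)$ is fixed, we have $|Z_j^\la|\approx1/\rho$. Therefore
\begin{equation}\label{ker}
|d|^2/t\lesssim\nu^2\|h^\perp\|_X^2+\nu^{-2}\Omega.
\end{equation}

Next write $\cH(W)=\cL_\la+\cB$. Then $\ip{\cB h}h$ is the integral of a quadratic form in $(h_\rho,h/\rho)$. Its coefficients, and their $\DD$ and $t\pa_t$ derivatives, are $O(b+\si/(tL))$, where
\begin{equation*}
b=\Big(\frac{\la\rho}{\si+\la^2}+[v]\Big)[v].
\end{equation*}
By \eqref{vbound}, $b\lesssim(\la^2/t)\log(2+\rho/\la)$ for $\rho\leq t^{3/4}$, and $b\lesssim\min(\delta,\tau^{9/10})$ for $\rho\geq t^{3/4}$. Thus $b\lesssim\delta$ and $\int b\,(\rho+\la)^{-4}\lesssim1/t$. Since $|\pa_\rho Z_j^\la|+|Z_j^\la|/\rho\lesssim(\rho+\la)^{-2}$, we obtain, using \eqref{compare},
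\begin{equation}\label{Bbound}
\int\Big(b+\frac\si{tL}\Big)\Big(|h_\rho|^2+\frac{|h|^2}\si\Big)\lesssim\delta\big(\|h^\perp\|_X^2+\Omega\big)+\frac{|d|^2}t.
\end{equation}

Finally let $\Lambda=\DD+1$. This operator annihilates $1/\rho$, and $|\Lambda Z_j^\la|\lesssim\la^2\rho(\rho+\la)^{-4}$. Since $t\rho\tau^{-2}\leq(\si/(t\tau))^{1/2}$, it follows that
\begin{equation}\label{Lbound}
t\int\frac{|h||\Lambda h|}{\tau^2}\lesssim\Omega^{1/2}\|h^\perp\|_X+\frac{|d|^2}t+\frac{\la^2}t\|h^\perp\|_X^2.
\end{equation}

Let $\alpha=\la'/\la$, and let $\Lambda_\chi=\chi\Lambda+(\DD\chi)/2$, which is skew-symmetric. We define
\begin{equation*}
\cE=\ip{\cH(W)h}h-\alpha P+A_0\Omega,\qquad P=\ip{ih}{\Lambda_\chi h}=\ip{ih}{\chi\Lambda h}.
\end{equation*}
The quantity $|P|/t$ is controlled by \eqref{Lbound}. Hence \eqref{coer} follows from Lemma \ref{spectral} and \eqref{ker}--\eqref{Lbound}, by taking $\delta$ and $\nu$ small and then $A_0$ large.

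We turn to \eqref{dE}. The terms containing $F$ are bounded directly using \eqref{compare}, so we omit them. Then
\begin{equation*}
\begin{split}
&\ip{\cH(W)h}h'=\alpha\ip{(\la\pa_\la\cL_\la)h}h+\ip{(\pa_t\cB)h}h,\\
&P'=\ip{[\cL_\la,\Lambda_\chi]h}h+\ip{[\cB,\Lambda_\chi]h}h+\ip{ih}{(\pa_t\chi)\Lambda h}.
\end{split}
\end{equation*}
After an integration by parts, the forms $t\pa_t\cB$ and $[\cB,\Lambda_\chi]$ are bounded by \eqref{Bbound}. The terms involving $\pa_t\chi$ and $\alpha'$ are bounded by \eqref{Lbound}.

Scaling gives $[\cL_\la,\Lambda]=2\cL_\la+\la\pa_\la\cL_\la$. Replacing $\Lambda$ by $\Lambda_\chi$ changes the quadratic form by at most
\begin{equation*}
C\int_{\si\geq t}(|h_\rho|^2+|h|^2/\si)\lesssim\|h\|_*^2.
\end{equation*}
Thus the two terms containing $\la\pa_\la\cL_\la$ cancel in $\cE'$. What remains of them is $-2\alpha\ip{\cL_\la h^\perp}{h^\perp}+O(t^{-1}\|h\|_*^2)$, which is acceptable.

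In $\Omega'$, the time derivative of the weight contributes $O(\Omega/t)$. Since $\pa_\rho(\si/(t\tau))=2\rho/\tau^2$, the operator $H$ contributes $4\ip{ih}{\tau^{-2}\Lambda h}$, which is bounded by \eqref{Lbound}. By \eqref{L12}, the potential $\cL_\la-H$ contributes at most
\begin{equation*}
\frac C{t^2}\int\frac{\la^2\si}{(\si+\la^2)^2}|h|^2\lesssim\frac{|d|^2+\la^2\|h^\perp\|_X^2}{t^2}.
\end{equation*}
The weight and its $\DD$ derivative are $O(1/t)$, so $\cB$ contributes $O(1/t)$ times \eqref{Bbound}. This proves \eqref{dE}.

Finally, the eigenvalue equations give
\begin{equation*}
\la^2a_\pm'=\pm\kappa a_\pm+\ip{\cB h+iF}{Y_\mp(\cdot/\la)}+O\big((\la^2/t)\|h\|_X\big).
\end{equation*}
The term containing $\cB$ is also $O((\la^2/t)\|h\|_X)$, by the bounds on $b$ and the decay of $Y_\mp$. Now \eqref{da} follows from \eqref{compare}, since $\la\leq t$.
\end{proof}

\begin{lemma}\label{high}
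Let $N$ be large in terms of $k$. Assume that $w=W+h$ solves \eqref{rot} on $[T_1,T_2]\subseteq(0,t_0]$, with $h(t)\in\bigcap_jH^j$, and that
\begin{equation*}
\|h(t)\|_{L^2}\leq t^N,\qquad\|h(t)\|_{H^k}\leq t^{2N/3},\qquad\|h(T_1)\|_{H^k}\leq T_1^{3N/4}.
\end{equation*}
Then $\|h(t)\|_{H^k}\leq t^{2N/3}/2$ on $[T_1,T_2]$.
\end{lemma}

\begin{proof}
By interpolation, $\|h\|_{H^{k-1}}\leq t^{2N/3+N/(3k)}$. Let $\varrho=t^{2N/3+N/(3k)-M}$, where $M$ may increase from line to line. For large $N$ this is much smaller than $t^{2N/3}$.

By \eqref{structure}, the equation for $h$ is $\pa_th=-i\bg(w)Hh+\ldots$. The omitted terms are the error of $W$, and a smooth expression in $h$ and its first derivatives which vanishes at $h=0$. Near the origin we regard this as an equation for the radial function $\widetilde h$ on $\R^4$. There $H$ becomes $-\Delta$ and $h_\rho=\widetilde h+x\cdot\nabla\widetilde h$, so the parity of $\Gamma$ and $K$ removes all negative powers of $\rho$. The coefficients and their relevant derivatives are $O(t^{-M})$.

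We count $\pa_t$ as two derivatives. In the products below at most one factor of $h$ carries more than $n+1$ derivatives, and the other factors are estimated in $L^\infty$. Using the equation repeatedly, we get
\begin{equation}\label{timeder}
\|\pa_t^jh-(-i\bg(w))^jH^jh\|_{H^{k-2j}}+\|\pa_t^jh\|_{H^{k-2j-1}}\lesssim\varrho,\qquad j\leq n.
\end{equation}
In particular $\|\pa_tw\|_{L^\infty}\lesssim1/t$. The function $y=\pa_t^nh$ satisfies
\begin{equation*}
\pa_ty=-i\cH(w)y+f,\qquad\|f+in(\pa_t\bg(w))H\pa_t^{n-1}h\|_{H^1}\lesssim\varrho.
\end{equation*}
Indeed, in all the other terms of the Leibniz expansion, each factor of $h$ carries at most $2n-1$ derivatives. Hence $\|f\|_{H^1}\leq C_kt^{2N/3-1}$ and $\|f\|_{L^2}+\|y\|_{L^2}\lesssim\varrho$.

For any $y_1,y_2\in H^1$ we have
\begin{equation*}
\begin{split}
\ip{\cH(w)y_1}{y_2}={}&\ip{\bg(w)\pa_\rho y_1}{\pa_\rho y_2}+\ip{\si^{-1}y_1}{y_2}\\
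&+O\big(t^{-M}(\|y_1\|_{H^1}\|y_2\|_{L^2}+\|y_1\|_{L^2}\|y_2\|_{H^1})\big),
\end{split}
\end{equation*}
and the remainder obeys the same bound when its coefficients are differentiated in $t$. Let $\cE_k=\ip{\cH(w)y}y$. By \eqref{timeder}, $\cE_k$ is comparable to $\|h\|_{H^k}^2$ up to an error $O(\varrho^2)$, with constants depending only on $k$. Moreover
\begin{equation*}
|\cE_k'|=\big|\ip{(\pa_t\cH(w))y}y+2\ip{\cH(w)y}f\big|\leq C_kt^{4N/3-1}.
\end{equation*}
Integrating from $T_1$, we get $\|h(t)\|_{H^k}^2\leq C_k(N^{-1}t^{4N/3}+t^{3N/2}+\varrho^2)$. The lemma follows.
\end{proof}

\subsection{Construction of the solution}
Fix $T\in(0,t_0)$. For $\beta\in[-1,1]$, let $W+h$ be the solution of \eqref{rot} with
\begin{equation*}
h(T)=\beta\,T^{N+1/4}\,Y_+(\cdot/\la(T)).
\end{equation*}
It exists locally and is smooth, by Theorem A. At time $T$ we have $a_+=\beta T^{N+1/4}$, $a_-=0$, $\|h\|_*\lesssim T^{N+1/4}$, and $\|h\|_{H^k}\leq T^{3N/4}$. We claim that, for as long as $t\leq t_0$ and $|a_+|\leq t^{N+1/4}$, the solution exists and satisfies
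\begin{equation}\label{boot}
\|h(t)\|_*\leq t^N,\qquad\|h(t)\|_{H^k}\leq t^{2N/3}.
\end{equation}

Assume \eqref{boot} on an interval starting at $T$. Lemma \ref{high} and \eqref{compare} improve the second bound. The function $F=\pa_th+i\cH(W)h$ consists of the error of $W$ and of terms at least quadratic in $h$. Therefore
\begin{equation*}
\|F\|_{H^1}\lesssim t^{2N}+t^{4N/3-M}\lesssim t^{N+1}.
\end{equation*}
By \eqref{da},
\begin{equation}\label{modes}
\la^2a_\pm'=\pm\kappa a_\pm+O(t^{N+1/2}).
\end{equation}
Since $a_-(T)=0$, this gives $|a_-|\lesssim t^{N+1/2}$. Integrating \eqref{dE} and using \eqref{coer}, we get
\begin{equation*}
\|h(t)\|_*^2\leq C(N^{-1}+t^{1/2})t^{2N}.
\end{equation*}
This improves the first bound in \eqref{boot}. The claim follows by continuity and the continuation criterion in Theorem A.

At any time when $|a_+|=t^{N+1/4}$, \eqref{modes} shows that $t^{-N-1/4}|a_+|$ has a positive derivative, because $\la^2\ll t/N$. The solution depends continuously on $\beta$, locally uniformly in $(t,\rho)$, by Theorem A, compactness, and uniqueness. Consider the two sets of $\beta$ for which $t^{-N-1/4}a_+$ first leaves $[-1,1]$, before time $t_0$, through $1$ and through $-1$ respectively. These sets are relatively open and disjoint, and they contain $1$ and $-1$ respectively. Hence some $\beta$ belongs to neither. For this $\beta$ the bounds \eqref{boot} hold on $[T,t_0)$.

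We now let $T\to0$. By \eqref{boot} and the equation, a subsequence converges locally to a solution $W+h$ on $(0,t_0)$, with $\|h(t)\|_{H^k}\leq t^{2N/3}$. Since $\pa_th$ is locally bounded in $H^{k-2}$, the function $h$ is continuous with values in $H^{k-1}$.

Undoing the rotation gives a solution $s\in e_0+C((0,t_0):H^{k-1})$ of \eqref{spin}. The bound on $\||Ds|\|_{L^2}$ and the convergence to $\mathcal Q$ follow from Proposition \ref{appsol}(a),(b). Since $k$ is arbitrarily large, Theorem \ref{thm3} is proved. \qed

\section{The Ishimori systems and the proof of Theorem \ref{thm1}}\label{ishi}

For $\ep=1$, Theorem \ref{thm1} follows from Theorem \ref{thm3} and the time reversal symmetry of \eqref{profile}. Assume now $\ep=-1$.

\subsection{The defocusing case}
Let $\mu=-1$, and let $R_1,R_2$ be the Riesz transforms. In \cite[section 6]{BIK} the derivatives $\psi_1,\psi_2$ of $s$ in a Coulomb frame are combined into $\Phi_\pm=\psi_1\pm i\psi_2\in C(I(f):H^4)$. These functions satisfy $|\Phi_+|^2+|\Phi_-|^2=2|Ds|^2$ and
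\begin{equation*}
(i\pa_t+\pa_1^2-\pa_2^2)\Phi_\pm=-\tfrac12\Phi_\pm\,(R_1^2-R_2^2)|\Phi_\pm|^2.
\end{equation*}
Thus $\Phi_\pm/2$ solve the defocusing Davey--Stewartson II equation in the normalization of \cite{NRT}. By \cite[Theorem 1.4]{NRT}, every $L^2$ datum for that equation has a unique global solution in $C(\R:L^2)\cap L^4_{x,t}$, whose $L^4$ norm is bounded in terms of the $L^2$ norm of the datum. By local uniqueness,
\begin{equation*}
\||Ds|\|_{L^4(\R^2\times I(f))}\leq C(\||Df|\|_{L^2}).
\end{equation*}
Theorem A then gives $I(f)=\R$.

\subsection{The focusing case}
Let $\mu=1$ and $z=x_1+ix_2$. Let $w$ be the image of $s$ under the stereographic projection $y\to(y_1+iy_2)/(1+y_0)$. Suppose that $w=F/G$, where $F$ and $G$ are polynomials in $z$ without common zeros. Then $\ze=2\log(|F|^2+|G|^2)$, and \eqref{spin} becomes
\begin{equation*}
\pa_tw=2iw''-\frac{4i\overline w\,w'^2}{1+|w|^2}+2iw'\pa_z\ze=2i\Big(w''+\frac{2G'}Gw'\Big).
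\end{equation*}
This holds if $\pa_tF=2iF''$ and $\pa_tG=2iG''$, which gives Ishimori's multi-vortex solutions \cite{Is}. In particular,
\begin{equation*}
w=\frac z{z^2+4i(t-1)}
\end{equation*}
defines a solution for $t<1$. It is smooth, and $\nabla^js=O(|z|^{-1-j})$ at infinity, so it belongs to every $\HH^k$. Since $|\pa_zw(0,t)|=1/(4(1-t))$, it cannot be continued to $t=1$. This completes the proof of Theorem \ref{thm1}. \qed

\appendix
\section{Proof of Lemma \ref{spectral}}

Conjugation by multiplication by $i$ interchanges $L_1$ and $L_2$, so we may assume $\mu=1$. In the variable $\log\rho$, the space $X$ becomes $H^1(\R)$. The form $\ip{L_jf}f$ becomes that of $-\pa^2+1$ plus an exponentially decaying potential, and $Z_j$ becomes an eigenfunction with eigenvalue $0$. The function $Z_1$ is positive, while $Z_2$ has exactly one zero. By Sturm's theorem, $L_1\geq0$ and the form of $L_2$ has index one. Their kernels in $X$ are spanned by $Z_1$ and $Z_2$.

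To find $Y_\pm$ we follow the argument used for the NLS in \cite{DM}. Consider the operator on $L^2$
\begin{equation*}
L_1^{1/2}L_2L_1^{1/2}=L_1^2-L_1^{1/2}\frac{16}{1+\si^2}L_1^{1/2}.
\end{equation*}
It is a relatively compact perturbation of $L_1^2$, so its essential spectrum lies in $[0,\infty)$. Since $Z_1\notin L^2$, the operator $L_1$ is injective on $L^2$. Hence $L_1^{1/2}$ maps the domain of $L_1^2$ onto a dense subset of $H^1$, on which the form of $L_2$ takes negative values. The operator above therefore has an eigenvalue $-\kappa^2<0$, with a real eigenfunction $f$.

Let $Y_2=L_1^{1/2}f$ and $Y_1=\kappa^{-1}L_2Y_2$. Then $L_1Y_1=-\kappa Y_2$, so $Y_\pm=Y_1\pm iY_2$ satisfy $\cL_1Y_\pm=\pm i\kappa Y_\pm$. We have
\begin{equation*}
Y_\pm=-(H\mp i\kappa)^{-1}(\cL_1-H)Y_\pm.
\end{equation*}
The resolvent gains two derivatives and preserves polynomial weights, and $\cL_1-H$ is a smooth potential which is $O((1+\si)^{-2})$. Iterating, we see that $Y_\pm$ are smooth and rapidly decreasing. Moreover
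\begin{equation*}
\kappa\ip{iY_+}{Y_-}=2\ip{L_1Y_1}{Y_1}=-2\ip{L_2Y_2}{Y_2}>0,
\end{equation*}
so we can normalize $\ip{iY_+}{Y_-}=1$.

The hyperplane $\{f\in X:\ip f{Y_1}=0\}$ is the orthogonal complement of the negative direction $Y_2$ for the form of $L_2$. Thus this form is nonnegative on the hyperplane, and vanishes there exactly on the multiples of $Z_2$. Both forms are compact perturbations of $\|\cdot\|_X^2$. So, modulo their kernels, $L_1$ is coercive on $X$ and $L_2$ is coercive on the hyperplane. Since $\ip{ih}{Y_++Y_-}=-2\ip{\Im h}{Y_1}$, the lemma follows. \qed

\end{document}
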